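\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ldr}[1]{\mathcal{L}_{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Jets of Poisson structures]{Jets of Poisson structures\\
and the failure of Borel's lemma}
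\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a formal Poisson structure need not be the Taylor series of a
smooth one, even to second order. This follows from a universality theorem,
which encodes the formal, smooth or analytic solvability of any system of
polynomial differential equations in the realizability of $2$-jets by Poisson
structures. We deduce also that the $2$-jet of a smooth Poisson structure need
not be that of an analytic one, and that the realizability of a $2$-jet is
undecidable. All the examples come from Lie algebroids.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
\label{sect:intro}

The local theory of Poisson structures, as it has developed since
\cite{Weinstein83}, usually proceeds in two stages. A normal form is first
found for the Taylor series at a singular point, and one then asks whether it
can be attained by analytic or smooth coordinates. The linearization theorems
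of \cite{Conn84,Conn85} and the Levi decompositions of \cite{Zung03,MoZu04}
are of this kind; see \cite{DuZu05} for an account.

These theorems start from a structure which is already smooth or analytic. A
more basic question is whether every formal Poisson structure is the Taylor
series of a smooth one. Borel's lemma supplies a smooth bivector field with
the given Taylor series, but its Jacobi identity holds only up to a flat
error. There is no difficulty in dimension two, where the Jacobi identity is
empty, nor for structures with a convergent formal normal form. For analytic
equations which involve no derivatives, every formal solution is the Taylor
series of a smooth solution \cite{Tougeron76} and agrees to any given order
with an analytic one \cite{Artin68}. The corresponding question for the Jacobi
identity belongs to the folklore of the subject. We recall it from the survey
\cite{Bordemann08}, but have not traced its first appearance, and we know of no
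earlier answer in any dimension greater than two. Obstructions of finite order
to extending a jet are familiar (see \cite{FeMa22} for jets along
submanifolds), but they affect formal and smooth structures alike.

In this paper we answer the question in the negative. We construct a formal
Poisson structure whose $2$-jet is not the $2$-jet of any smooth Poisson
structure (Corollary \ref{cor:borel}). Order two is the lowest at which this
can happen.

The example is one case of our main result (Theorem \ref{main} and Corollary
\ref{cor:pde}), which says that the Jacobi identity is universal among
polynomial differential equations. To each solution of such a system we attach
a Poisson structure. Conversely, from \emph{any} Poisson structure with the
same $2$-jet we recover a solution, which is formal, smooth or analytic if the
Poisson structure is. It follows that the $2$-jet of a smooth Poisson
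structure need not be that of an analytic one (Corollary \ref{cor:analytic}),
and that no algorithm decides whether a $2$-jet comes from a Poisson structure
(Corollary \ref{cor:undecidable}). Our structures are dual to Lie algebroids,
so Borel's lemma fails for Lie algebroids as well.

The method resembles the description of double Lie algebroids due to
Gracia-Saz, Jotz Lean, Mackenzie and Mehta \cite{GJMM14}, which builds on
\cite{GrMe10}. They decompose a double vector bundle and evaluate the
compatibility condition on homogeneous generators. The condition then becomes
a finite list of equations on connections and bundle maps, organized into
$2$-term representations up to homotopy. We work in the opposite
direction: we prescribe the equations, and design a graded bundle on which the
Jacobi identity produces them. No theorem of \cite{GJMM14} is needed. The new
difficulty is that a Poisson structure with a given $2$-jet comes with neither
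a grading nor a base manifold, and both have to be constructed.

Several ingredients are borrowed. The passage between transversal
filtrations and connections with a parameter is the Rees construction of
Deligne and Simpson \cite{Simpson97}, and the underlying Lie algebroid is that
of the tangent groupoid \cite{Connes94}. Describing a graded bundle by its
weight vector field follows \cite{GrRo12}, and \S\ref{subsect:homog} is a
Poincar\'e--Dulac argument with parameters. Guillemin and Sternberg
\cite{GuSt67} planted an unsolvable differential equation in a $G$-structure
to separate formal from smooth equivalence. Universality theorems for
algebraic equations are due to Mn\"ev \cite{Mnev88} and Vakil \cite{Vakil06},
and the equation used in \S\ref{subsect:undecidable} is taken from Denef and
Lipshitz \cite{DeLi84}.

The paper is arranged as follows. In \S\ref{sect:background} we put
differential equations in a bilinear form and recall the Rees construction. In
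\S\ref{sect:main} we state the main theorem and work out three examples. The
proof occupies \S\ref{sect:proof}.

\section{Background and definitions}
\label{sect:background}

\subsection{Formal, smooth and analytic Poisson structures}

We work over $\R$. By a \textbf{class} we mean one of the words \emph{formal},
\emph{smooth} and \emph{analytic}. A function of that class is, respectively,
a formal power series, a $C^\infty$ germ or an analytic germ at a given point.
We use three standard facts, valid in each class: the implicit function
theorem holds; a flat connection has a parallel frame; and the local ring of
functions is Henselian.

A bivector field $\pi$ at $0\in\R^N$ defines a bracket $\{f,g\}=\pi(df,dg)$,
and $\pi$ is a \textbf{Poisson structure} if this bracket satisfies the Jacobi
identity. A Lie algebroid with anchor $\rho$ defines a Poisson structure on
its dual bundle by
\[
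\{e,e'\}=[e,e'],\qquad \{e,f\}=\rho(e)f,\qquad \{f,f'\}=0,
\]
for sections $e,e'$ and functions $f,f'$ on the base.

\begin{definition}
A $2$-jet at $0$ of a bivector field on $\R^N$ is \textbf{realizable} in a
given class if it is the $2$-jet of a Poisson structure of that class.
\end{definition}

\subsection{Bilinear systems}
\label{subsect:bilinear}

Let $W=\R\times\R^m\times\R^n$, with standard basis
$\eps_0,\dots,\eps_{m+n}$. A \textbf{graph} is a $W$-valued function at
$0\in\R^m$ of the form $\sigma(z)=(1,z,y(z))$. We write $\partial_i$ for
$\partial/\partial z_i$.

\begin{definition}
A \textbf{bilinear system} is a bilinear map $\beta\colon W\times W\to U$ to a
finite-dimensional vector space. A graph $\sigma$ is a \textbf{solution} if
\begin{equation}
\label{eq:system}
\beta(\sigma,\sigma)=0,\qquad \beta(\sigma,\partial_i\sigma)=0
\quad (i=1,\dots,m),
\end{equation}
and is \textbf{admissible} if these equations hold at $z=0$.
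\end{definition}

Now consider a finite system of differential equations
\begin{equation}
\label{eq:pde}
p(j^ru)=0,\qquad j^ru=\bigl(z,(\partial^\alpha u)_{|\alpha|\le r}\bigr),
\end{equation}
for a vector-valued function $u$ at $0\in\R^m$. Here $p$ is a vector-valued
polynomial in the jet coordinates $\xi=(z,u_\alpha)$.

\begin{lemma}
\label{lem:bilinear}
There are a bilinear system $\beta$ and a polynomial map $\Phi$ from the jet
space to $W$ with the following properties.
\begin{enumerate}
\item For every $u$, the function $\sigma_u=\Phi(j^ru)$ is a graph. It is a
solution if $p(j^ru)=0$, and is admissible if $p(j^ru)$ has zero $1$-jet at
$0$.
\item Let $\sigma$ be a solution with $\sigma(0)=\Phi(\xi_0)$, where
$p(\xi_0)=0$. Then $\sigma=\sigma_u$ for a solution $u$ of \eqref{eq:pde} of
the same class, and $j^ru(0)=\xi_0$.
\end{enumerate}
If $p$ has rational coefficients, then so do $\beta$ and $\Phi$, and they can
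be computed from $p$.
\end{lemma}

\begin{proof}
Let $D=\max(1,\deg p)$. Introduce a coordinate $w_\lambda$ for each monomial
$\lambda$ in $\xi$ of degree at most $D$, listing $1,z_1,\dots,z_m$ first.
Then $p$ corresponds to a linear function $\hat p$ of $w$. The $1$-forms
\begin{gather*}
w_1\,dw_{\lambda\mu}-w_\lambda\,dw_\mu-w_\mu\,dw_\lambda
\quad(\deg\lambda\mu\le D),\\
w_1\,dw_{u_\alpha}-\sum_iw_{u_{\alpha+e_i}}\,dw_{z_i}\quad(|\alpha|<r),
\qquad\qquad w_1\,d\hat p
\end{gather*}
are the components of $\beta_0(w,dw)$ for a bilinear map $\beta_0$ with values
in some space $U$. Let $W$ be the space of pairs $(w,v)$ with $v\in U$, and
put
\[
\beta\bigl((w,v),(\dot w,\dot v)\bigr)=\beta_0(w,\dot w)-\dot w_1v .
\]
Let $\Phi(\xi)=(w,\beta_0(w,w))$, where $w_\lambda=\lambda(\xi)$. On a graph
$w_1=1$, so \eqref{eq:system} says that $v=\beta_0(w,w)$ and that the three
families of forms vanish. This gives (1).

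In (2), the first family shows that $w_{\lambda\mu}-w_\lambda w_\mu$ is
constant, and hence zero. So $\sigma=\Phi(\xi(z))$ for a function $\xi$ with
$\xi(0)=\xi_0$. The second family gives $\xi=j^ru$. The third shows that
$p(j^ru)$ is constant, and hence zero.
\end{proof}

\subsection{Moving filtrations and their Lie algebroids}
\label{subsect:rees}

Let $\fk=\bigoplus_c\fk^c$ be a finite-dimensional Lie algebra with
$[\fk^c,\fk^{c'}]\subseteq\fk^{c+c'}$, where $\fk^c=0$ unless $0<c<\frac12$.
A \textbf{graded frame} consists of functions $s_\nu$ at $0\in\R^m$, with
values in $\fk^{c_\nu}$ and forming a basis of $\fk$, together with integers
$d_\nu\ge0$ called the \textbf{degrees}. Write
\[
\partial_is_\nu=\sum_\lambda\Gamma_{i\nu}^\lambda(z)\,s_\lambda,\qquad
[s_\mu,s_\nu]=\sum_\lambda C_{\mu\nu}^\lambda(z)\,s_\lambda .
\]
Let $F_d$ be the module spanned by the $s_\nu$ with $d_\nu\le d$.

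\begin{definition}
A graded frame is a \textbf{variation} if, for all $d$, $d'$ and $i$,
\begin{enumerate}
\item[(V1)] $[F_d,F_{d'}]\subseteq F_{d+d'}$,
\item[(V2)] $\partial_iF_d\subseteq F_{d+1}$.
\end{enumerate}
\end{definition}

Condition (V2) is Griffiths transversality. Let $N=2m+2+\dim\fk$, and give
$\R^N$ the coordinates $h,z_i,t,a_i,x_\nu$. The \textbf{bivector field of a
graded frame} is defined by
\begin{equation}
\label{eq:bivector}
\begin{gathered}
\{h,t\}=t,\qquad \{h,a_i\}=a_i,\qquad
\{h,x_\nu\}=(c_\nu+d_\nu)\,x_\nu,\qquad \{a_i,z_j\}=\delta_{ij}\,t,\\
\{a_i,x_\nu\}=\sum_\lambda t^{\,1+d_\nu-d_\lambda}\,
\Gamma_{i\nu}^\lambda\,x_\lambda,\qquad
\{x_\mu,x_\nu\}=\sum_\lambda t^{\,d_\mu+d_\nu-d_\lambda}\,
C_{\mu\nu}^\lambda\,x_\lambda .
\end{gathered}
\end{equation}
Terms with a negative power of $t$ are omitted, and all other pairs of
coordinates have bracket zero.

\begin{proposition}
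\label{prop:rees}
The bivector field of a variation is a Poisson structure. It is dual to a Lie
algebroid with base coordinates $(z,t)$ and frame $h,a_i,x_\nu$.
\end{proposition}

\begin{proof}
By (V1) and (V2), the omitted terms are zero. The Jacobi identity is
polynomial in $t$, so we may check it after inverting $t$. Let $\delta$ be the
derivation of $\fk$ equal to $c$ on $\fk^c$. Consider the product of the
tangent Lie algebroid of the $(z,t)$-space with the Lie algebra
$\R\delta\ltimes\fk$. Its sections
\[
h=t\,\partial_t+\delta,\qquad a_i=t\,\partial_i,\qquad
x_\nu=t^{d_\nu}s_\nu
\]
are independent, and their brackets and anchors are given by
\eqref{eq:bivector}.
\end{proof}

We assign \textbf{weight} $0$ to the coordinates $\theta=(h,z)$, weight $1$ to
$t$ and the $a_i$, and weight $c_\nu+d_\nu$ to $x_\nu$. The coordinates
$\eta=(t,a,x)$ thus have positive weights $\omega_j$. For every graded frame
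the bracket \eqref{eq:bivector} adds weights, and $\{h,\cdot\}$ is the weight
vector field
\[
S=\sum_j\omega_j\,\eta_j\frac{\partial}{\partial\eta_j}.
\]

\section{Main theorem and examples}
\label{sect:main}

In this section we attach a Lie algebra to each bilinear system, and a graded
frame to each graph. We then state the main theorem and apply it to three
particular equations.

\subsection{The bivector field of a graph and the main result}
\label{subsect:construction}

Fix a bilinear system $\beta\colon W\times W\to U$ and a graph $\sigma$. Let
$P,Q,T,R,R'$ be five copies of $W$. Let $V_1,V_2,V_3$ be three copies of
$\R^{m+3}$, with standard basis $e_1,\dots,e_{m+3}$, and put
\[
\mathbf 1=(1,\dots,1),\qquad
v(z)=(1+z_1,\ \dots,\ m+z_m,\ m+1,\ m+2,\ m+3).
\]
The following table defines a graded vector space $\fk$ and a graded frame.
The word `all' stands for a fixed constant basis of the summand, and
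$\partial\sigma$ stands for $\partial_1\sigma,\dots,\partial_m\sigma$.
\[
\renewcommand{\arraystretch}{1.15}
\begin{array}{c|c|c|c|c}
\fk^c & 100\,c & \text{degree }0 & \text{degree }1 & \text{degree }2\\ \hline
\R k_1,\ \R k_2,\ \R k_3 & 1,\ 2,\ 4 & k_1,\ k_2,\ k_3 & & \\
R' & 19 & \sigma & \eps_1,\dots,\eps_{m+n} & \\
P & 20 & & \sigma,\ \partial\sigma & \eps_{m+1},\dots,\eps_{m+n}\\
Q & 21 & \sigma & \partial\sigma & \eps_{m+1},\dots,\eps_{m+n}\\
T & 22 & & \text{all} & \\
R & 23 & \sigma & \eps_1,\dots,\eps_{m+n} & \\
U & 39 & & & \text{all}\\
V_1 & 7 & \mathbf 1,\ v(z) & e_1,\dots,e_{m+1} & \\
V_2,\ V_3 & 8,\ 15 & \text{all} & &
\end{array}
\]
The bracket $R'\times P\to U$ is $\beta$, and the bracket $V_1\times V_2\to
V_3$ is the componentwise product. The elements $k_i$ act by the arrows
\begin{equation}
\label{eq:square}
\vcenter{\xymatrix{
P\ar[r]^{k_1}\ar[d]_{k_2} & Q\ar[d]^{k_2} & \\
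T\ar[r]_{k_1} & R & R',\ar[l]^{k_3}
}}
\end{equation}
each of which is the identity of $W$. Apart from those given by skew-symmetry,
all other brackets are zero.

This is a Lie algebra. Indeed, the summands other than the $\R k_i$ form a
two-step nilpotent Lie algebra. The three operators in \eqref{eq:square} kill
its derived algebra and take values in its centre, so they are derivations,
and they commute with one another.

We write $\pi_\sigma$ for the bivector field of this graded frame. It lives on
$\R^N$ with
\begin{equation}
\label{eq:N}
N=5m+14+5\dim W+\dim U .
\end{equation}
The frame has determinant $\pm1$. Hence the functions
$\Gamma_{i\nu}^\lambda$ and $C_{\mu\nu}^\lambda$ are polynomials in $\sigma$
and its first two derivatives, and the $2$-jet of $\pi_\sigma$ at $0$ is a
polynomial function of the $3$-jet of $\sigma$. This polynomial has rational
coefficients if $\beta$ does.

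We can now state the main result, which is proved in \S\ref{sect:proof}.

\begin{theorem}
\label{main}
Let $\beta$ be a bilinear system and let $\sigma$ be an admissible graph.
\begin{enumerate}
\item If $\sigma$ is a solution, then $\pi_\sigma$ is a Poisson structure of
the same class as $\sigma$, and is dual to a Lie algebroid.
\item If the $2$-jet of $\pi_\sigma$ at $0$ is realizable in some class, then
$\beta$ has a solution of that class with the same $1$-jet at $0$ as $\sigma$.
\end{enumerate}
\end{theorem}

In (2) the class need not be that of $\sigma$, and nothing is assumed about
the realizing structure beyond its $2$-jet. Together with Lemma
\ref{lem:bilinear}, the theorem gives the following.

\begin{corollary}
\label{cor:pde}
To each system \eqref{eq:pde} one can attach an integer $N$, and to each
function $u$ a $2$-jet $\tau(u)$ of a bivector field on $\R^N$, depending
polynomially on the $(r+3)$-jet of $u$ at $0$, so that the following hold.
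\begin{enumerate}
\item If $u$ is a solution, then $\tau(u)$ is realizable in the class of $u$,
by the dual of a Lie algebroid.
\item If $p(j^ru)$ has zero $1$-jet at $0$ and $\tau(u)$ is realizable in some
class, then \eqref{eq:pde} has a solution of that class with the same $r$-jet
at $0$ as $u$.
\end{enumerate}
If $p$ has rational coefficients, then so does $\tau$, and it can be computed
from $p$.
\end{corollary}

\begin{remark}
Let $\sigma$ be a solution, and let $B$ be the Lie algebroid spanned by the
$a_i$. For each summand of $\fk$, the corresponding $x_\nu$ span a
representation of $B$. In the language of \cite{GJMM14}, the two arrows $k_1$
in \eqref{eq:square} then become $2$-representations of $B$ with zero
curvature, and $k_2$ is a morphism between them. These four maps are
invertible for $t\ne0$. Their degeneration at $t=0$ records $\sigma$ and its
tangent plane, and the connection on $Q$ forces this plane to be tangent. The
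summands $V_i$ play no part in the equation; they are used only in
\S\ref{subsect:zeros}.
\end{remark}

\subsection{A formal Poisson structure which is not smooth}

We use Euler's equation in the complex domain. Take $m=2$ and
$\zeta=z_1+iz_2$. Let $W=\R\times\C\times\C^3$, with coordinates
$(s,\zeta,u,w,v)$, and let $U=\C^2$. Marking the second argument with dots, we
define
\[
\beta=\bigl(\,s\dot w+w\dot s-2\zeta\dot\zeta,\ \
w\dot u-(u-\zeta)\dot\zeta-v\dot s\,\bigr).
\]
On a graph $s=1$. The equation $\beta(\sigma,\sigma)=0$ says that $w=\zeta^2$
and $v=wu-(u-\zeta)\zeta$, and the rest of \eqref{eq:system} reduces to
\begin{equation}
\label{eq:euler}
\zeta^2\,du=(u-\zeta)\,d\zeta .
\end{equation}
This has exactly one solution in $\C[[\zeta]]$, namely the divergent series
\[
\hat u=\sum_{k\ge1}(k-1)!\,\zeta^k .
\]
A smooth solution of \eqref{eq:euler} would satisfy $\zeta^2\,\partial
u/\partial\bar\zeta=0$. It would therefore be holomorphic near $0$, with
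Taylor series $\hat u$, which is impossible. So $\beta$ has a formal solution
and no smooth one. Here \eqref{eq:N} gives $N=73$, and Theorem \ref{main}
yields the following.

\begin{corollary}
\label{cor:borel}
There is a formal Poisson structure at $0\in\R^{73}$ whose $2$-jet is not the
$2$-jet of any smooth Poisson structure. It is dual to a formal Lie algebroid
over $\R^3$, which is therefore not the Taylor series of any smooth Lie
algebroid.
\end{corollary}

\begin{remark}
The order cannot be lowered, since the $1$-jet of a formal Poisson structure
vanishing at $0$ is itself a linear Poisson structure. We have not tried to
minimize the dimension, and we do not know whether Borel's lemma holds for
Poisson structures on $\R^3$. Nor do we treat the different question of
realizing a formal deformation by a smooth one-parameter family.
\end{remark}

\subsection{A smooth Poisson structure which is not analytic}

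Take $m=1$ and consider
\[
\tfrac12z^3u'+(1+z^2)\,u=1 .
\]
The only formal solution is $\sum_k(-1)^kk!\,z^{2k}$, so there is no analytic
solution. On the other hand, the function
\[
u(z)=\int_0^\infty\frac{e^{-s}\,ds}{1+sz^2}
\]
is smooth on $\R$. It is a solution, since integration by parts gives
\[
\tfrac12z^3u'+z^2u=\int_0^\infty\frac{z^2e^{-s}\,ds}{(1+sz^2)^2}=1-u .
\]
Corollary \ref{cor:pde} now applies.

\begin{corollary}
\label{cor:analytic}
There is a smooth Poisson structure, dual to a Lie algebroid, whose $2$-jet at
some point is not the $2$-jet of any analytic Poisson structure.
\end{corollary}

\subsection{The realization problem is undecidable}
\label{subsect:undecidable}

By Matiyasevich's theorem \cite{Matiyasevich70}, no algorithm decides whether
a polynomial $q$ with integer coefficients, in any number $m$ of variables,
has a zero in $\N^m$.

\begin{corollary}
\label{cor:undecidable}
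Fix one of the three classes. No algorithm decides, given $N$ and a $2$-jet
with rational coefficients of a bivector field on $\R^N$, whether this jet is
realizable in that class.
\end{corollary}

\begin{proof}
Let $q$ have degree $r\ge1$. Following \cite{DeLi84}, consider the equation
\begin{equation}
\label{eq:DL}
(1-z_1)\cdots(1-z_m)\;q(z_1\partial_1,\dots,z_m\partial_m)\,u=1 .
\end{equation}
A series $\sum u_\alpha z^\alpha$ solves it if and only if
$q(\alpha)u_\alpha=1$ for all $\alpha\in\N^m$. If $q$ has a zero in $\N^m$,
there is thus no solution in any class. If it has none, then
$|q(\alpha)|\ge1$, and $\sum z^\alpha/q(\alpha)$ is an analytic solution.

We can check directly whether $q$ has a zero with $|\alpha|\le r+3$. If it
does not, put $u_0=\sum_{|\alpha|\le r+3}z^\alpha/q(\alpha)$. This satisfies
\eqref{eq:DL} up to order $r+3$. By Corollary \ref{cor:pde}, the jet
$\tau(u_0)$ is rational and computable, and it is realizable if and only if
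$q$ has no zero in $\N^m$.
\end{proof}

\section{Proof of the theorem}
\label{sect:proof}

Part (1) follows from Proposition \ref{prop:rees}. Indeed, the table shows
that (V2) holds for every graph, and that the arrows in \eqref{eq:square} and
the bracket $V_1\times V_2\to V_3$ satisfy (V1). For the bracket $R'\times
P\to U$, condition (V1) says that $[F_0R',F_1P]=0$, and this is
\eqref{eq:system}.

For part (2), fix a class and a Poisson structure $\pi$ of that class with the
same $2$-jet as $\pi_\sigma$. From now on all brackets are those of $\pi$, and
$O(3)$ denotes a term with zero $2$-jet at the origin. The vector field
$X=\{h,\cdot\}$ satisfies
\begin{equation}
\label{eq:X}
X=S+O(3),\qquad X(h)=0,\qquad \ldr{X}\pi=0 .
\end{equation}
In \S\ref{subsect:zeros} we show that $X$ vanishes on a submanifold of
dimension $m+1$. In \S\ref{subsect:homog} we make $\pi$ homogeneous along this
submanifold, and in \S\ref{subsect:jacobi} we read off a solution from the
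Jacobi identity. A change of coordinates by terms $O(3)$ alters the $2$-jet of
neither $X$ nor $\pi$, since both vanish at the origin.

\subsection{The zeros of the Hamiltonian vector field}
\label{subsect:zeros}

The persistence of singular points is usually deduced from the vanishing of a
cohomology group \cite{CrFe10,DuWa06}. We use instead first integrals of a
lift of $X$ to a bundle of frames.

Let $G$ be the Lie group of $2$-jets of diffeomorphisms of $(\R^N,0)$. It acts
linearly on the space $\mathcal J$ of $1$-jets at $0$ of bivector fields.
Regard $S$ as an element of the Lie algebra $\mathfrak g$ of $G$. Let
$H\subseteq G$ be its centralizer, with Lie algebra $\mathfrak h$. Since $\ad
S$ is diagonalizable, it is invertible on $\mathfrak g/\mathfrak h$. For a
point $q\in\R^N$, let $\pi_q\in\mathcal J$ be the $1$-jet of $\pi$ at $q$,
translated to the origin.

\begin{lemma}
\label{lem:invariants}
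There are analytic functions $\kappa_1,\dots,\kappa_m$ near $\pi_0\in\mathcal
J$, invariant under the elements of $H$ near the identity, such that the map
$z\mapsto\kappa(\pi_{(0,z,0)})$ has invertible derivative at $0$.
\end{lemma}

\begin{proof}
Let $E_1$, $E_2$ and $E_3$ be the spans of the coordinates of weights
$\frac7{100}$, $\frac8{100}$ and $\frac{15}{100}$. Their dimensions are $2$,
$m+3$ and $m+3$. For $\varpi\in\mathcal J$, let $b(\varpi)\in\Hom(E_1\otimes
E_2,E_3)$ be the corresponding block of the linear part of $\varpi$.

We claim that $H$ changes $b(\varpi)$ only through $GL(E_1)\times
GL(E_2)\times GL(E_3)$. The block $b(\varpi)$ depends only on the weight zero
part of $\varpi$, and $H$ commutes with the projection onto that part. So we
may represent $\varpi$ by a polynomial bivector field of weight zero. Let
$\fm$ be the maximal ideal and $I$ the ideal generated by $\eta$. The weights
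of $\eta$ are positive, so the $\varpi$-bracket of an element of $I$ with any
function lies in $I$. The bracket therefore induces a bilinear operation on
$I/\fm I$, of which $b(\varpi)$ is a block. An element of $H$ is represented
by a polynomial map which preserves weights. It preserves $I$ and the weight
spaces of $I/\fm I$, and the claim follows.

Now $e\mapsto\det b(\varpi)(e,\cdot)$ is a binary form of degree $m+3$ on
$E_1$. For the $1$-jet of $\pi_\sigma$ at $(0,z,0)$, its zeros in the
projective line are the points $v(z)-\lambda\mathbf 1$ with
\[
\lambda=1+z_1,\ \dots,\ m+z_m,\ m+1,\ m+2,\ m+3 .
\]
At $z=0$ they are simple, so they continue analytically to all $\varpi$ near
$\pi_0$. Let $\kappa_i(\varpi)$ be the cross-ratio of the $i$th zero with the
last three. It is invariant by the claim. For $\pi_\sigma$ it is a nonconstant
M\"obius function of $z_i$. The derivative in the statement depends only on
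the $2$-jet of $\pi$, so it is invertible.
\end{proof}

\begin{proposition}
\label{prop:zeros}
The vector field $X$ vanishes on a submanifold $\eta=\varphi(\theta)$, where
$\varphi$ is of the given class and $\varphi=O(3)$.
\end{proposition}

\begin{proof}
Let $\mathrm{Fr}\to\R^N$ be the bundle whose fibre at $q$ consists of the
$2$-jets of charts centred at $q$. Translations identify it with $\R^N\times
G$, and the $1$-jet of $\pi$ in the chart $(q,g)$ is $g\cdot\pi_q$. The
natural lift of $X$ to $\mathrm{Fr}$ commutes with the action of $G$. It
annihilates the function $(q,g)\mapsto g\cdot\pi_q$, because $\ldr{X}\pi=0$.
(In the formal class, apply this construction to smooth representatives of $X$
and $\pi$ and take Taylor series. The error is linear in the $1$-jet of
$\ldr{X}\pi$, and so is flat.)

The lift descends to a vector field $\widetilde X$ on
$\cP=\R^N\times(H\backslash G)$. It vanishes at the point $(0,H)$, since the
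$2$-jet of $X$ at $0$ is $S\in\mathfrak h$. Its linearization $\Lambda$ at
this point is block triangular, with diagonal blocks $S$ on $\R^N$ and $\pm\ad
S$ on $\mathfrak g/\mathfrak h$. So the eigenvalue $0$ of $\Lambda$ has
algebraic multiplicity $m+1$.

By Lemma \ref{lem:invariants} and \eqref{eq:X}, the functions $h$ and
$\kappa_i(g\cdot\pi_q)$ descend to $m+1$ first integrals of $\widetilde X$
near $(0,H)$, with independent differentials. Let $K$ be the common kernel of
these differentials at $(0,H)$. Then $\Lambda$ takes values in $K$, and so
induces zero on the quotient by $K$. This quotient has dimension $m+1$, and it
follows that $\Lambda$ is invertible on $K$.

Complete the first integrals to a system of coordinates on $\cP$. The vector
field $\widetilde X$ has components only along the remaining coordinates, and
their derivative with respect to those coordinates is invertible. By the
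implicit function theorem, $\widetilde X$ vanishes on a submanifold of
dimension $m+1$ with tangent space $\ker\Lambda$. Since the block on
$\mathfrak g/\mathfrak h$ is invertible, $\ker\Lambda$ projects isomorphically
onto $\{\eta=0\}\subseteq\R^N$. The submanifold therefore projects to a
submanifold $\eta=\varphi(\theta)$ on which $X$ vanishes. Finally,
$X(\eta_j)=\omega_j\eta_j+O(3)$ gives $\varphi=O(3)$.
\end{proof}

\subsection{Homogeneous coordinates}
\label{subsect:homog}

Let $\cO$ be the ring of functions of $\theta$ in the given class, and let
$\fm_0$ be its maximal ideal. Replace $\eta$ by $\eta-\varphi(\theta)$ and
take Taylor series in $\eta$. Then $\pi$ becomes a Poisson structure with
coefficients in $\cO[[\eta]]$, and the coefficients of $X$ lie in the ideal
$I=(\eta)$. Each coefficient of a series is a separate germ; no common domain
is required. Changes of coordinates by elements of $I$ act on $\cO[[\eta]]$
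through Taylor's formula.

\begin{proposition}
\label{prop:homog}
After a change of coordinates by elements of $I$ which are $O(3)$, the bracket
of any two coordinates is homogeneous, with weight the sum of their weights.
In particular, it lies in $\cO[\eta]$.
\end{proposition}

\begin{proof}
We first arrange that $X(\theta)=0$. The operator $X$ preserves each $I^k$,
and it acts $\cO$-linearly on the free module $I^k/I^{k+1}$. Modulo $\fm_0$
this action is that of $S$, which is invertible for $k\ge1$. Hence $X\colon
I\to I$ is bijective. For each coordinate $\theta_l$, let $\psi_l\in I$ be the
solution of $X(\psi_l)=X(\theta_l)$. Then $S(\psi_l)=O(3)$, and so
$\psi_l=O(3)$. We replace $\theta_l$ by $\theta_l-\psi_l$. In the new
coordinates $X$ is $\cO$-linear.

Next we arrange that $X$ preserves weights. On the free module
$M=\cO[[\eta]]/I^k$, the reduction of $X$ modulo $\fm_0$ is triangular, with
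diagonal part $S$. Since $\cO$ is Henselian, there is an $X$-invariant
decomposition $M=\bigoplus_\omega M_\omega$ such that $X-\omega$ is nilpotent
on $M_\omega/\fm_0M_\omega$. Consider two endomorphisms of free $\cO$-modules
of finite rank whose reductions have no common eigenvalue. Any linear map
which intertwines them is zero, because the linear equation expressing this is
invertible modulo $\fm_0$. Hence the decompositions are compatible as $k$
varies, and $M_\omega M_{\omega'}\subseteq M_{\omega+\omega'}$.

Let $\eta_j'\in I$ be the limit over $k$ of the components of $\eta_j$ in
$M_{\omega_j}$. For $k\ge3$, taking $2$-jets sends $M_\omega$ into the
$\omega$-eigenspace of $S$, so $\eta_j'=\eta_j+O(3)$. The monomials in $\eta'$
of degree less than $k$ form a basis of $M$, and those of weight $\omega$ lie
in $M_\omega$. They therefore span $M_\omega$. After replacing $\eta$ by
$\eta'$, the vector field $X$ preserves weights.

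Finally, decompose $\pi=\sum_\omega\pi^{(\omega)}$ into eigenvectors of
$\ldr{S}$. Since $X$ commutes with $S$, we have $\ldr{X}\pi^{(\omega)}=0$ for
each $\omega$. The weights $\omega_j$ are positive, so the bivector fields of
weight $\omega$ have bounded degree in $\eta$ and form a free $\cO$-module of
finite rank. On this module $\ldr{X}=\omega+\ldr{X-S}$ is $\cO$-linear. The
operator $\ldr{X-S}$ raises the order of vanishing at the origin, so it is
nilpotent modulo $\fm_0$. Thus $\ldr{X}$ is invertible when $\omega\ne0$, and
$\pi=\pi^{(0)}$.
\end{proof}

\subsection{The Jacobi identity on the homogeneous generators}
\label{subsect:jacobi}

We now have a homogeneous Poisson bracket on $\cO[t,a,x]$ with the same
$2$-jet as $\pi_\sigma$. Put $\cA=\cO[t,a]$, and let $J$ be the ideal
generated by the $x_\nu$. Since $0<c_\nu<\frac12$, the bracket of $x_\nu$ with
any coordinate has nonintegral weight, and so lies in $J$. Thus $J$ is a
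Poisson ideal, and the quotient $\cA$ inherits a Poisson bracket. The bracket
of two elements of $\cA$ has only integral weights, and so lies in $\cA+J^2$.

Let $\cN=J/J^2$. This is a free $\cA$-module with basis $x_\nu$. Let $\cN^c$
be spanned by the $x_\nu$ with $c_\nu=c$, and $F_d\cN$ by those with $d_\nu\le
d$. The Poisson bracket induces an $\cA$-bilinear Lie bracket on $\cN$, with
$[\cN^c,\cN^{c'}]\subseteq\cN^{c+c'}$. It also induces operators
$D_f=\{f,\cdot\}$ on each $\cN^c$, for $f\in\cA$. Since $\{J^2,J\}\subseteq
J^2$, the Jacobi identity gives
\begin{equation}
\label{eq:flat}
[D_f,D_g]=D_{\{f,g\}},\qquad D_f[x,x']=[D_fx,x']+[x,D_fx'],
\end{equation}
for $f,g\in\cA$ and $x,x'\in\cN$, where $\{f,g\}$ is the bracket of $\cA$.

All these structures are polynomial in $(t,a)$. We may therefore expand them,
in the given class, at the point
\[
o\colon\qquad h=0,\quad z=0,\quad t=1,\quad a=0 .
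\]
From now on we regard $\cN$ as a vector bundle over the germ of $\R^{2m+2}$ at
$o$.

\begin{proposition}
\label{prop:connection}
There is a flat connection $\nabla$ on $\cN$ which preserves each $\cN^c$ and
the bracket, and satisfies $\nabla_{\{f,\cdot\}}=D_f$. Moreover
\begin{equation}
\label{eq:VV}
[F_d\cN,F_{d'}\cN]\subseteq F_{d+d'}\cN,\qquad
\nabla_YF_d\cN\subseteq F_{d+1}\cN
\end{equation}
for every vector field $Y$.
\end{proposition}

\begin{proof}
In $\cA$, the bracket of two of the coordinates $h,z_i$ is a function of
$\theta$ which vanishes at $0$. Their brackets with $t$ and the $a_j$ are
linear in $(t,a)$, so their values at $o$ are determined by the $1$-jet of
$\pi$. By \eqref{eq:bivector} these values are
\[
\{h,t\}=1,\qquad \{h,a_j\}=0,\qquad \{z_i,t\}=0,\qquad
\{z_i,a_j\}=-\delta_{ij}.
\]
The Poisson structure is therefore nondegenerate at $o$, and the Hamiltonian
vector fields of the coordinates $h,z_i,t,a_i$ form a frame. Hence
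$\nabla_{\{f,\cdot\}}=D_f$ defines a connection. By \eqref{eq:flat} it is flat
and preserves the bracket.

The coefficient of $x_\lambda$ in $[x_\mu,x_\nu]$ is an element of $\cA$ of
weight $d_\mu+d_\nu-d_\lambda$. If $f$ is one of the coordinates
$h,z_i,t,a_i$, the coefficient of $x_\lambda$ in $D_fx_\nu$ has weight at most
$1+d_\nu-d_\lambda$. Since $\cA$ has no nonzero elements of negative weight,
\eqref{eq:VV} follows.
\end{proof}

Identify the fibre of $\cN$ at $o$ with the vector space $\fk$ by
$x_\nu\mapsto s_\nu(0)$, and trivialize $\cN$ by parallel sections. Then
$\nabla$ becomes ordinary differentiation, and the $F_d\cN$ become moving
subspaces of $\fk$. The bracket becomes a constant Lie bracket
$[\cdot\,,\cdot]'$ on $\fk$. It may differ from the bracket of
\S\ref{subsect:construction}, but the part which we need does not.

\begin{lemma}
\label{lem:constants}
For the bracket $[\cdot\,,\cdot]'$, the maps $k_2\colon P\to T$, $k_1\colon
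T\to R$ and $k_3\colon R'\to R$ are the identity of $W$, and the map $R'\times
P\to U$ is $\beta$. The maps $k_1\colon P\to Q$ and $k_2\colon Q\to R$ are
inverse to each other.
\end{lemma}

\begin{proof}
The coefficient of $x_\lambda$ in $[x_\mu,x_\nu]$ is a homogeneous polynomial
in $(t,a)$ of degree $e=d_\mu+d_\nu-d_\lambda$, with coefficients in $\cO$.
The table shows that $e\le1$ for the first four maps in the statement. If $e$
is $0$ or $1$, the value of the coefficient at $o$ is determined by the
$2$-jet of $\pi$, and so equals $C_{\mu\nu}^\lambda(0)$. If $e<0$ the
coefficient is zero. In that case $C_{\mu\nu}^\lambda(0)=0$ as well, because
$\sigma$ is admissible and so (V1) holds at $z=0$. This proves the first
assertion.

There is no summand with $100\,c=3$, so $[k_1,k_2]'=0$. By the Jacobi
identity, the square in \eqref{eq:square} commutes for $[\cdot\,,\cdot]'$.
Hence the composite $P\to Q\to R$ is the identity of $W$.
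\end{proof}

The next proposition completes the proof of Theorem \ref{main}.

\begin{proposition}
The system $\beta$ has a solution of the given class with the same $1$-jet as
$\sigma$.
\end{proposition}

\begin{proof}
Write $F_dP$ for the part of $F_d\cN$ in the summand $P$, and similarly for
the other summands. Put $L=F_0R'$ and $E=F_1P$. These are subbundles of the
trivial bundle with fibre $W$, of ranks $1$ and $m+1$. Let $\phi$ be the
constant isomorphism $k_1\colon P\to Q$. By Lemma \ref{lem:constants} and the
first inclusion in \eqref{eq:VV},
\[
L\subseteq F_0R,\qquad \phi^{-1}(F_0Q)\subseteq F_0R,\qquad
\phi(E)\subseteq F_1Q .
\]
In each case the ranks agree, so equality holds. Thus $\phi(L)=F_0Q$ and
$\phi(E)=F_1Q$. It follows that $L\subseteq E$ and, by the second inclusion in
\eqref{eq:VV}, that the derivatives of any section of $L$ lie in $E$. The
first inclusion also gives $\beta(L,E)\subseteq F_1U=0$.

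Let $x$ be the generator of $L$ among the $x_\nu$, regarded as a $W$-valued
function. Its value at $o$ is $\sigma(0)$. Dividing $x$ by its
$\eps_0$-component, we obtain a section $\tilde\sigma=(1,\tilde z,\tilde y)$
of $L$, and we have shown that
\begin{equation}
\label{eq:final}
\beta(\tilde\sigma,\tilde\sigma)=0,\qquad
\beta(\tilde\sigma,d\tilde\sigma)=0,\qquad \tilde\sigma(o)=\sigma(0).
\end{equation}

Let $Y_i$ be the value at $o$ of the vector field $\{a_i,\cdot\}$. The
derivative of $x$ along $Y_i$ is the value of $D_{a_i}x$ at $o$. Modulo
$\sigma(0)$ this is determined by the $1$-jet of $\pi$, and by
\eqref{eq:bivector} it equals $\partial_i\sigma(0)$. Both $d\tilde\sigma(Y_i)$
and $\partial_i\sigma(0)$ have zero $\eps_0$-component, so they are equal.

In particular, $\tilde z$ is a system of coordinates on the affine subspace
through $o$ spanned by $Y_1,\dots,Y_m$. In these coordinates the restriction
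of $\tilde\sigma$ is a graph of the given class, with the same $1$-jet as
$\sigma$. By \eqref{eq:final} it is a solution.
\end{proof}

\end{document}
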